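\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{mathrsfs}
\usepackage[headings]{fullpage}
\usepackage{paralist}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{discussion}[equation]{Discussion}
\newtheorem{observation}[equation]{Observation}

\newcommand{\calO}{\mathcal O}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calI}{\mathcal I}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
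\newcommand{\frakm}{\mathfrak m}
\newcommand{\frakn}{\mathfrak n}
\newcommand{\frakq}{\mathfrak q}
\newcommand{\ints}{\mathbb Z}
\newcommand{\rats}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Rees}{\mathscr R}
\newcommand{\minus}{\smallsetminus}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\RR}{R}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\image}{Im}

\begin{document}

\title{$F$-rational singularities of geometric genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Results}

Let $(R,\frakm)$ be a $d$-dimensional normal isolated singularity with a
desingularization $Z\to\Spec R$. The \emph{geometric genus} of $R$ is the
length of $\HH^{d-1}(Z,\calO_Z)$. If $R$ is a rational singularity, then
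$\HH^i(Z,\calO_Z)=0$ for every $i>0$, so the geometric genus is zero.

By theorems of K.~E.~Smith~\cite{Smith}, N.~Hara~\cite{Hara} and
V.~B.~Mehta and V.~Srinivas~\cite{MS}, a singularity of characteristic zero
is rational if and only if its reductions modulo large primes are
$F$-rational. How large the prime must be depends on the singularity. In a
fixed characteristic, $F$-rational rings are pseudo-rational~\cite{Smith},
but this says only that the map $\HH^{d-1}(Z,\calO_Z)\to\HH^d_\frakm(R)$ is
zero. The vanishing of the cohomology itself is known in dimension two
(J.~Lipman~\cite{Lip78}), for regular rings (A.~Chatzistamatiou and
K.~R\"ulling~\cite{CR}) and for $i=1$ (S.~Ishii and
K.-i.~Yoshida~\cite{IY}). J.~Baudin, T.~Kawakami and L.~R\"osler~\cite{BKR}
treat $i=d-1$ for singularities of klt type. For the general problem, see
S.~Kov\'acs~\cite{Kovacs} and the example of L.~Ma
in~\cite[Example~3.2]{IY}.

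One might hope that $F$-rational singularities are rational at least when the
characteristic is large compared with the dimension. This is what happens
for three-dimensional klt singularities~\cite{HW,ABL}, and the terminal
singularities of B.~Totaro~\cite{Totaro} that are not Cohen--Macaulay have
dimension growing with the characteristic. We show that there is no such
bound in any dimension $d\geq4$.

\begin{theorem}\label{theorem:genus}
Let $\Bbbk$ be an algebraically closed field of characteristic $p\geq5$ and
let $d\geq4$. There exist a $d$-dimensional normal affine variety $X$ over
$\Bbbk$ and a closed point $o\in X$ such that:
\begin{asparaenum}
\item $X\minus\{o\}$ is smooth and $R=\calO_{X,o}$ is $F$-rational;
\item $X$ has a desingularization, and every desingularization $Z\to X$
satisfies
\[
\HH^{d-1}(Z,\calO_Z)\simeq\Bbbk,\qquad \HH^1(Z,\omega_Z)\simeq\Bbbk,\qquad
\HH^i(Z,\calO_Z)=0\quad\text{for }0<i<d-1.
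\]
\end{asparaenum}
\end{theorem}

Thus, in every characteristic $p\geq5$, there is a four-dimensional isolated
$F$-rational singularity that is not rational and violates
Grauert--Riemenschneider vanishing. In particular, ``of klt type'' cannot be
replaced by ``$F$-rational'' in the main theorem of~\cite{BKR}.

Our second result concerns Rees algebras. In characteristic zero, if $R$ and
$\Proj\Rees_R(I)$ have rational singularities, then so does $\Rees_R(I^n)$
for $n\gg0$; see E.~Hyry~\cite{Hyry}. M.~Koley and M.~Kummini~\cite{KK},
following Hara, K.-i.~Watanabe and Yoshida~\cite{HWY}, looked for analogues
of Hyry's results for $F$-rationality. They obtain one in dimension three,
for a base ring that is a \emph{rational}
singularity~\cite[Theorem~1.2]{KK}. The analogue with an $F$-rational base
ring fails from dimension four on, even when the blow-up is regular.

\begin{theorem}\label{theorem:rees}
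The $F$-rational ring $(R,\frakm)$ of Theorem~\ref{theorem:genus} has an
$\frakm$-primary ideal $I$ such that $\Rees_R(I)$ is normal and
$\Proj\Rees_R(I)$ is regular, but $\Rees_R(I^n)$ is not Cohen--Macaulay, and
hence not $F$-rational, for any $n\geq1$.
\end{theorem}

The variety $X$ is obtained by contracting a divisor $E$ in a variety $Y$
that fails to be Cohen--Macaulay at exactly one point $y\in E$. We arrange
that $\HH^{d-1}_y(\calO_Y)\to\HH^{d-1}(Y,\calO_Y)$ is an isomorphism of
one-dimensional spaces. The two classes then cancel in the local cohomology
of $R$, while the second one survives on a desingularization. The global
class lives in the conormal sheaf of $E$, not in $\calO_E$. This sheaf can be
chosen very freely, which is what keeps the dimension independent of $p$.

Several ingredients are borrowed. Local cohomology of invariant rings is
computed from group cohomology as in~\cite{ES,Fogarty}; compare the wild
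quotients of~\cite{Totaro}. For the use of Veronese subrings to discard
unwanted classes, see~\cite{Singh}. Graded rings of $\rats$-divisors come
from~\cite{Demazure,Watanabe}, and the use of Serre vanishing to make
Frobenius injective from~\cite{Hara,MS}. The generic fibre of $Y\to E$ is a
form of the affine line of the kind studied in~\cite{Russell}.

We do not treat $p=2,3$ or $d=3$, and we do not decide whether strongly
$F$-regular singularities are rational.

Section~\ref{section:prelims} collects the known results that we use and some
lemmas. The singularity of $Y$ at $y$ is constructed in
Section~\ref{section:quotient}, and the contraction $Y\to X$ in
Section~\ref{section:cone}. The last two sections prove the theorems.

\section{Preliminaries}\label{section:prelims}

From now on $\Bbbk$ is algebraically closed of characteristic $p\geq5$, and
$d\geq4$. Varieties are over $\Bbbk$, and $F$ is the absolute Frobenius map.
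For a normal variety $Y$, we write $\Tr:F_*\omega_Y\to\omega_Y$ for the trace
of $F$. Twists by Weil divisors are taken to be reflexive.

\subsection*{$F$-rationality and duality}

\begin{remark}\label{remark:Frational}
An excellent $d$-dimensional local domain $(R,\frakm)$ is $F$-rational if and
only if it is Cohen--Macaulay and $0^*_{\HH^d_\frakm(R)}=0$~\cite{Smith}.
This submodule is stable under Frobenius. It has finite length if
$\Spec R\minus\{\frakm\}$ is regular, since each element of $\frakm$ then has
a power that annihilates it~\cite[Theorem~3.9]{Velez}.
\end{remark}

\begin{discussion}\label{discussion:duality}
Let $Y$ be a $d$-dimensional normal variety, proper over an affine variety
$X$. Let $E$ be the fibre over a closed point $o$, and $y\in E$ a closed
point. By Grothendieck duality and local duality, $\HH^i_E(Y,\calO_Y)$ and
$\HH^i_y(\calO_Y)$ are the Matlis duals of $\HH^{-i}(Y,\omega_Y^\bullet)_o$
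and $\HH^{-i}(\omega^\bullet_{Y,y})$. The natural map
$\HH^i_y\to\HH^i_E$ is dual to restriction to the stalk. For $i=d$, the
Frobenius actions are dual to $\Tr$ on $\HH^0(Y,\omega_Y)$ and on
$\omega_{Y,y}$.

Suppose that $Y\minus\{y\}$ is Cohen--Macaulay, that $\HH^i_y(\calO_Y)=0$ for
$i\leq d-2$, and that $\HH^j(Y,\omega_Y)=0$ for $j>0$. The cohomology sheaves
of $\omega_Y^\bullet$ are then $\omega_Y$ in degree $-d$ and a skyscraper
sheaf at $y$ in degree $1-d$. Hence
$\HH^i_y(\calO_Y)\to\HH^i_E(Y,\calO_Y)$ is an isomorphism for every
$i\leq d-1$.
\end{discussion}

\subsection*{Desingularizations}

A \emph{desingularization} is a proper birational morphism from a smooth
variety. The higher direct images of the structure sheaf are the same for all
desingularizations of a given variety~\cite[Theorem~1]{CR}.

\begin{remark}\label{remark:toric}
We say that a variety has \emph{toric singularities} if it is \'etale-locally
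isomorphic to a simplicial toric variety. Such a variety is
$\rats$-factorial and Cohen--Macaulay, and its trace map $\Tr$ is surjective.
In any characteristic it has a projective desingularization that is an
isomorphism over the smooth locus~\cite[Section~8]{Wlo}; see
also~\cite{Bergh}. The higher direct images of the structure sheaf vanish.
Indeed, the question is \'etale-local, the vanishing holds for toric
desingularizations~\cite[Chapter~I, \S3]{KKMS}, and the choice of
desingularization is immaterial.
\end{remark}

\begin{observation}\label{observation:graded}
Let $\Gm$ act with finite stabilizers on a smooth affine variety $U$. Then
$U/\Gm$ has toric singularities. To see this, let $z\in U$ have stabilizer
$\boldsymbol\mu_l$. Its orbit is closed, so there is a homogeneous function
$f$ of degree $l$ with $f(z)=1$. This function maps the orbit isomorphically
onto $\Gm$, so $U_1=\{f=1\}$ is smooth at $z$. Now
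$\{f\neq0\}/\Gm=U_1/\boldsymbol\mu_l$, and the action of $\boldsymbol\mu_l$
is \'etale-locally linear at the fixed point $z$.

Let $A$ be a finitely generated positively graded normal domain over
$A_0=\Bbbk$, of dimension at least two and smooth away from the vertex
$\frakn$. For sufficiently divisible $l$, the blow-up of $A_{\geq l}$ is
\[
C=\Spec_{\Proj A}\bigoplus_{n\geq0}\widetilde{A(n)}
=\bigl((\Spec A\minus\{\frakn\})\times\mathbb A^1\bigr)/\Gm .
\]
Hence $C$ has toric singularities, and
$\HH^i(C,\calO_C)=\bigoplus_{n\geq0}\HH^{i+1}_\frakn(A)_n$ for $i>0$.
\end{observation}

\subsection*{Nilpotent operators}

Let $M$ be a $\rats$-graded module over $\Bbbk[\partial]/(\partial^p)$, where
$\deg\partial=1$. Put
\[
M^\partial=\ker\partial,\qquad
\HH^{\od}(M)=\ker\partial^{p-1}/\image\partial,\qquad
\HH^{\ev}(M)=\ker\partial/\image\partial^{p-1}.
\]
Set $n_{2i}=ip$ and $n_{2i+1}=ip+1$. We write $\HH^j(M)$ for the cohomology
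of the complex
\[
C(M):\quad M\xrightarrow{\ \partial\ }M(n_1)\xrightarrow{\partial^{p-1}}
M(n_2)\xrightarrow{\ \partial\ }M(n_3)\xrightarrow{\partial^{p-1}}\cdots .
\]
For $j\geq1$, the space $\HH^j(M)_e$ is $\HH^{\od}(M)_{e+n_j}$ or
$\HH^{\ev}(M)_{e+n_j}$, according to the parity of $j$. It is zero if $M$ is
free.

On tensor products over $\Bbbk$, the operator $\partial$ acts by the Leibniz
rule. The tensor product of a free module with any module is free. For
$1\leq\ell\leq p$, let $V_\ell=\Bbbk[\partial]/(\partial^\ell)$, generated in
degree $0$. A finite-dimensional graded module is a direct sum of shifts of
these, called \emph{blocks}. If $\ell<p$, then $\HH^{\od}(V_\ell)$ is spanned
by the generator and $\HH^{\ev}(V_\ell)$ by the socle.

\begin{lemma}\label{lemma:blocks}
Let $1\leq a,b,c\leq p$.
\begin{asparaenum}
\item $\HH^{\ev}(V_a\otimes V_b)$ lives in degrees at most $p-2$.
\item For $W=V_a\otimes V_b\otimes V_c$, the space $\HH^{\od}(W)$ lives in
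degrees at most $p-2$, and $\HH^{\ev}(W)$ in degrees at most $2p-4$.
\item For $W=V_{p-1}^{\otimes3}$, these two spaces are concentrated in degrees
$p-2$ and $2p-4$ respectively.
\end{asparaenum}
\end{lemma}

\begin{proof}
We have $V_a\otimes V_b=\Bbbk[\xi_1,\xi_2]/(\xi_1^a,\xi_2^b)$, with
$\partial$ acting as $\xi_1+\xi_2$. So this module is generated in degrees at
most $a-1$.

(a): We may assume that $a<p$. Tensor
$0\to V_{p-a}(-a)\to V_p\to V_a\to0$ with $V_b$. The middle term is free, so
$\HH^{\ev}(V_a\otimes V_b)_i\simeq\HH^{\od}(V_{p-a}\otimes V_b)_{i+1-a}$.
This is zero unless $i+1-a\leq p-a-1$.

(b): By (a), every non-free block of $V_a\otimes V_b$ lies in degrees at most
$p-2$. Its tensor product with $V_c$ is therefore generated in degrees at
most $p-2$. The socle of a non-free block lies at most $p-2$ degrees above
its generator.

(c): For $a=p-1$, the sequence in (a) gives
$\HH^{\ev}(V_{p-1}\otimes M)_i\simeq\HH^{\od}(M)_{i+2-p}$ and
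$\HH^{\od}(V_{p-1}\otimes M)_i\simeq\HH^{\ev}(M)_i$ for every $M$. Apply this
three times, starting with $M=\Bbbk$.
\end{proof}

\section{A quotient singularity}\label{section:quotient}

\begin{notation}\label{notation:S}
Put $g=2p-1$ and $h=p-1$. Let
\[
S=\Bbbk[x_1,\ldots,x_{d-3},a,b,s],\qquad
\deg x_i=\deg a=1,\quad\deg b=\tfrac2g,\quad\deg s=\tfrac1h .
\]
Let $\partial$ be the derivation of degree $1$ given by
\[
\partial x_i=x_i^2,\qquad\partial a=a^2-2b^g,\qquad
\partial b=-ab,\qquad\partial s=-s^p .
\]
If we write $a=z_1+z_2$, $b=(z_1z_2)^{1/g}$ and $s=z_3^{1/h}$, then
$\partial$ is induced by the rule $\partial z_i^e=ez_i^{e+1}$ for
$e\in\ints_{(p)}$, because $g\equiv h\equiv-1\pmod p$. In particular
$\partial^p=0$. The subring $\bar S=\Bbbk[x_1,\ldots,x_{d-3},a,b]$ is stable
under $\partial$; we identify it with $S/sS$.

Let $\gamma=\deg(bs)=\frac2g+\frac1h$, so $0<\gamma<\frac12$. Set
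\[
(\epsilon,v)=
\begin{cases}
(2,\ 2b^{2p}s-abs^p)&\text{if $d$ is even},\\
(0,\ bs)&\text{if $d$ is odd},
\end{cases}
\qquad \nu=n_{d-2}-\epsilon,\qquad\mu=\nu-\gamma .
\]
Thus $\nu=p-2$ if $d=4$, and $\nu\geq p+1$ otherwise. For a graded module
$M$, let $M^{(\mu)}$ be its part in degrees belonging to $\mu\ints$. Define
\[
A=(S^\partial)^{(\mu)},\qquad\bar A=(\bar S^\partial)^{(\mu)},\qquad
I_n=A\cap s^nS .
\]
Then $A=\bar A\oplus I_1$. We write $\frakn$ for the homogeneous maximal
ideal of any of these rings.
\end{notation}

\begin{observation}\label{observation:free}
Multiplying degrees by $gh$ gives the variables the weights $gh$, $2h$ and
$g$, and turns $\mu$ into the integer
\[
m=\nu gh-2h-g .
\]
Since $g=2h+1$ and $h$ is even, $m$ is prime to all these weights. Also
$m\equiv\nu+3\pmod p$, which is $1$ or $4$, so $p\nmid m$. Hence
$(-)^{(\mu)}$ takes the invariants of the \'etale group $\boldsymbol\mu_m$,
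which acts freely away from the origin.

The derivation $\partial$ vanishes only at the origin, on $\Spec S$ as well
as on $\Spec\bar S$. At any other closed point there is a function $f$ that
vanishes there and for which $\partial f$ is a unit. Then
$w=\partial^{p-1}(f^{p-1})\equiv-(\partial f)^{p-1}\pmod f$ is a unit killed
by $\partial$, and $u=\partial^{p-2}(f^{p-1})/w$ satisfies $\partial u=1$.
Near that point, each of the modules $M=S$, $sS$, $\bar S$, $sS/s^2S$
therefore equals $\bigoplus_{i<p}M^\partial u^i$. It follows that $\HH^j(M)$
has finite length for $j\geq1$. It also follows that the normal domains $A$
and $\bar A$ are smooth away from their vertices.
\end{observation}

\begin{lemma}\label{lemma:classes}
\begin{asparaenum}
\item For $1\leq j\leq d-1$, we have $\HH^j(S)^{(\mu)}=0$ unless $j=d-2$. The
class of $v$, which has degree $-\mu$, is a basis of $\HH^{d-2}(S)^{(\mu)}$.
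\item $\HH^j(\bar S)^{(\mu)}=0$ for $1\leq j\leq d-1$.
\item $\HH^j(sS/s^2S)^{(\mu)}=0$ for $1\leq j\leq d-3$, and the class of $v$
is a basis of $\HH^{d-2}(sS/s^2S)^{(\mu)}$.
\item $I_1/I_2=((sS/s^2S)^\partial)^{(\mu)}$.
\end{asparaenum}
\end{lemma}

\begin{proof}
For $\theta\in\ints_{(p)}$, let $\ell(\theta)\in\{1,\ldots,p\}$ be congruent
to $1-\theta$ modulo $p$. The module $M_\theta=z^\theta\Bbbk[z]$ is the direct
sum of a free module and the block of length $\ell(\theta)$ generated by
$z^\theta$. In particular, $\Bbbk[x_i]$ is the sum of $\Bbbk$ and a free
module.

Fix $\kappa\in\ints$, and let $\theta,\theta'$ be the fractional parts of
$\kappa/g$ and $\kappa/h$. The part of $S$ in degrees
$-\kappa\mu+\ints=\kappa\gamma+\ints$ is
\[
\Bbbk[x_1,\ldots,x_{d-3}]\otimes(M_\theta\otimes M_\theta)^{\mathrm{sym}}
\otimes M_{\theta'},
\]
where sym denotes the invariants for $z_1\leftrightarrow z_2$. As $p$ is odd,
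its cohomology $\HH^j$, for $j\geq1$, is the symmetric part of that of
\[
W_\kappa=\Bbbk[\xi_1,\xi_2,\xi_3]/
(\xi_1^{\ell(\theta)},\xi_2^{\ell(\theta)},\xi_3^{\ell(\theta')}),
\qquad\partial=\xi_1+\xi_2+\xi_3 .
\]
Here $1\in W_\kappa$ stands for $(z_1z_2)^\theta z_3^{\theta'}$, of degree
$e_\kappa=2\theta+\theta'\in[0,3)$. A class in $\HH^j(S)_{-\kappa\mu}$ is thus
represented by a symmetric form in the $\xi$'s of degree
\[
i=n_j-\kappa\mu-e_\kappa .
\]
The same description holds for $\bar S$ and for $sS/s^2S$, with $\xi_3$ set
to zero. For these two modules only $\kappa\equiv0$, respectively
$\kappa\equiv1\pmod h$, occurs. We now look for non-zero classes with
$1\leq j\leq d-1$.

\underline{$\kappa<0$}: By Lemma~\ref{lemma:blocks}(b), $i\leq p-2$ for odd
$j$ and $i\leq2p-4$ for even $j$. In both cases $|\kappa|\mu<p$. If $d\geq5$,
then $\mu>p$. If $d=4$, then $2\mu>2p-5\geq p$. So $d=4$ and $\kappa=-1$;
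since $h\geq4$, this case concerns only $S$. Here
$W_{-1}=V_{p-1}^{\otimes3}$ and $e_{-1}=3-\gamma$, so $i=p-4$, $2p-5$, $2p-4$
for $j=1,2,3$. Lemma~\ref{lemma:blocks}(c) excludes all three.

\underline{$\kappa=0$}: Here $W_0=\Bbbk$ and $i=n_j>0$, so there is no class.

\underline{$\kappa\geq2$}: Since $i\geq0$, we need $\kappa\mu\leq n_{d-1}$.
If $d\geq5$, then $2\mu>2\nu-1\geq n_{d-1}$. If $d=4$, then $3\mu>p+1=n_3$.
So $d=4$ and $\kappa=2$, and again only $S$ is concerned. Now $e_2=2\gamma$
and $i=n_j-2p+4$, which forces $p=5$, $j=3$ and $i=0$. But
$W_2=V_3^{\otimes3}$, and for $p=5$ the coefficient of $\xi_1^2\xi_2^2$ in
$\partial^{p-1}(1)$ is $6\neq0$. So there is no class.

\underline{$\kappa=1$}: Here
$W_1=\Bbbk[\xi_1,\xi_2,\xi_3]/(\xi_1^2,\xi_2^2,\xi_3^2)$, on which
$\partial^{p-1}=0$, and $i=n_j-n_{d-2}+\epsilon$. For $j\leq d-3$ we get
$i<0$. For $j=d-1$ and odd $d$, we get $i=p-1>3$. For $j=d-1$ and even $d$,
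we get $i=3$, and $\xi_1\xi_2\xi_3\in\image\partial$. There remains $j=d-2$,
where $i=\epsilon$. If $d$ is odd, the cohomology has basis $1$. If $d$ is
even, it is the space of symmetric quadratic forms killed by $\partial$, with
basis $2\xi_1\xi_2-(\xi_1+\xi_2)\xi_3$. In both cases this element
corresponds to $v$. With $\xi_3=0$, the cohomology has basis $1$,
respectively $2\xi_1\xi_2$. This proves (a), (b) and (c).

For (d), let $f\in\bar S^\partial$ be homogeneous, with
$\deg(fs)=-\kappa\mu$. Then $\kappa<0$ and $\kappa\equiv1\pmod h$, so
$\kappa\leq-3$. The class of $fs$ in $\HH^{\ev}(sS/s^2S)$ is represented by a
form in $\xi_1,\xi_2$ of degree greater than $3\mu-3>p-2$. It is zero by
Lemma~\ref{lemma:blocks}(a). In particular $f=\partial f_1$ for a homogeneous
$f_1\in\bar S$. Then $fs+f_1s^p$ belongs to $I_1$ and lifts $fs$.
\end{proof}

\begin{proposition}\label{proposition:germ}
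\begin{asparaenum}
\item $\HH^i_\frakn(A)=0$ for $i\leq d-2$, and
$\HH^{d-1}_\frakn(A)\simeq\Bbbk$. Frobenius is injective on
$\HH^d_\frakn(A)$. All the local cohomology of $A$ lies in negative degrees.
\item $\bar A$ is Cohen--Macaulay, and $\HH^{d-1}_\frakn(\bar A)$ lies in
negative degrees.
\item $I_1/I_2$ is a maximal Cohen--Macaulay $\bar A$-module. There exists
$\zeta\in\HH^{d-1}_\frakn(I_1)$ whose image
$\bar\zeta\in\HH^{d-1}_\frakn(I_1/I_2)$ is non-zero and killed by $\frakn$.
\end{asparaenum}
\end{proposition}

\begin{proof}
Let $M$ be one of the four modules of Observation~\ref{observation:free}, and
let $e=\dim M$. Take local cohomology of the triangle
$M^\partial\to C(M)\to\tau^{\geq1}C(M)$. The last term has finite-length
cohomology. Since $M$ is Cohen--Macaulay, $\HH^i_\frakn(C(M))=0$ for $i<e$
and $\HH^e_\frakn(C(M))\subseteq\HH^e_\frakn(M)$. Hence $M^\partial$ has depth
at least two, the connecting map $\HH^j(M)\to\HH^{j+1}_\frakn(M^\partial)$ is
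bijective for $1\leq j\leq e-2$, and the sequence
\[
0\to\HH^{e-1}(M)\to\HH^e_\frakn(M^\partial)\to\HH^e_\frakn(M)
\]
is exact. Apply $(-)^{(\mu)}$ and Lemma~\ref{lemma:classes}. This gives the
lower local cohomology, together with inclusions
$\HH^d_\frakn(A)\subseteq\HH^d_\frakn(S)$ and
$\HH^{d-1}_\frakn(\bar A)\subseteq\HH^{d-1}_\frakn(\bar S)$. The assertions
about degrees and Frobenius follow.

Let $\zeta$ be the image of the class of $v$ in $\HH^{d-2}(sS)$. The
connecting maps are natural in $M$, so $\bar\zeta$ spans the one-dimensional
submodule $\HH^{d-2}(sS/s^2S)^{(\mu)}$ of $\HH^{d-1}_\frakn(I_1/I_2)$.
\end{proof}

\begin{discussion}\label{discussion:filtrations}
Let $E$ be a prime divisor in a normal variety $Y$. Put
$\calK=\ker(\Tr:F_*\omega_Y\to\omega_Y)$. We filter $\calO_Y$, $\omega_Y$ and
$\calK$ by
\[
\calI_n=\calO_Y(-nE)\ \ (n\geq0),\qquad
\omega_n=\omega_Y(-(n-1)E),\quad\calK_n=\calK\cap F_*\omega_n\ \ (n\geq1).
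\]
The graded pieces $\gr_n\calO$, $\gr_n\omega$ and $\gr_n\calK$ are
torsion-free coherent $\calO_E$-modules.

Consider $Y=\Spec A$ and $E=\Spec\bar A$, so that $\calI_n$ corresponds to
$I_n$. The element $s^{pm}\in A$ has divisor $pmE$. Multiplication by it shows
that the three sequences of graded pieces are periodic in $n$. A finitely
generated torsion-free $\bar A$-module has $\HH^1_\frakn$ of finite length.
We can therefore fix an $\frakn$-primary $\bar A$-ideal $\frakq$ that kills
$\HH^1_\frakn$ of all these graded pieces.
\end{discussion}

\section{A twisted cone}\label{section:cone}

In this section we spread the morphism $\Spec A\to\Spec\bar A$ over a
projective base, in such a way that the zero section can be contracted.

\begin{notation}\label{notation:t}
Write $V_0=\Spec\bar A$, and $y$ for its vertex. Let $K=\Frac\bar A$ and
$K'=\Frac\bar S^{(\mu)}$. Since $m$ is prime to $pgh$, there are powers
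$\rho,\chi$ of $x_1^p$ such that $\deg(\rho s)$ and $\deg\chi+1$ belong to
$\mu\ints$. Put $t=\rho s$ and $\sigma_0=\chi\rho^{-h}\in K$. The derivation
$\chi\partial$ restricts to a derivation $\delta_0$ of $K'$ with kernel $K$,
and it sends $t$ to $-\sigma_0t^p$.

The divisor of the semi-invariant $\rho\in\bar S^\partial$ descends to a Weil
divisor $\Delta_0$ on $V_0$, and $m\Delta_0$ is Cartier. We have
\[
S^{(\mu)}=\bigoplus_{n\geq0}\{f\in K':f\rho^n\in\bar S\}\,t^n,
\qquad I_1/I_2=\HH^0(V_0,\calO(\Delta_0))\,t .
\]
In the first formula, the coefficients of $t^n$ are the sections of the
pull-back of $n\Delta_0$ to $\Spec\bar S^{(\mu)}$.
\end{notation}

\begin{lemma}\label{lemma:base}
There exist a normal projective variety $E$ with function field $K$ and a Weil
divisor $\Delta$ on $E$ such that:
\begin{asparaenum}
\item $(E,\Delta)$ and $(V_0,\Delta_0)$ agree on an affine open neighbourhood
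$V$ of $y$, and $E\minus\{y\}$ is smooth;
\item $\HH^i(E,\calO_E)=0$ for $i>0$;
\item $\HH^i(E,\calO_E(\Delta))=0$ for $i<d-1$, and the image of
$\bar\zeta\in\HH^{d-1}_y(\calO_E(\Delta))$ is a basis of
$\HH^{d-1}(E,\calO_E(\Delta))$.
\end{asparaenum}
\end{lemma}

\begin{proof}
Consider the projective cone $\Proj\bar A[w]\supseteq V_0$, where
$\deg w=\mu$. For $i>0$, its structure sheaf has $i$th cohomology
$\bigoplus_{n\geq1}\HH^i_\frakn(\bar A)_{n\mu}=0$. Away from $y$ it has toric
singularities, by Observation~\ref{observation:graded}. Resolving these as in
Remark~\ref{remark:toric}, we obtain a projective variety $E_1\supseteq V_0$
that is smooth away from $y$ and satisfies~(b).

Let $\Delta_1$ be the closure of $\Delta_0$ minus a sufficiently ample
effective divisor that misses $y$. By Proposition~\ref{proposition:germ}(c),
$\calO(\Delta_1)$ is a Cohen--Macaulay sheaf. Serre duality and vanishing
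give $\HH^i(E_1,\calO(\Delta_1))=0$ for $i<d-1$, and
$\HH^{d-1}(E_1,\calO(\Delta_1))$ is dual to
$L=\HH^0(E_1,\omega_{E_1}(-\Delta_1))$. By local duality, $\bar\zeta$ is a
non-zero linear form on the fibre of $\omega_{E_1}(-\Delta_1)$ at $y$. We may
assume that this sheaf is globally generated. Then $\bar\zeta$ induces a
non-zero linear form $\lambda$ on $L$.

Let $r=\dim L$. The evaluations at smooth points span the dual of $L$. Choose
smooth points $P_1,\ldots,P_{r-1}$ whose evaluations complete $\lambda$ to a
basis. Let $\pi:E\to E_1$ be the blow-up of these points, $\Gamma$ its
exceptional divisor, and $\Delta=\pi^*\Delta_1+(d-1)\Gamma$. Then (a) and (b)
hold.

Since $\dim E=d-1$, the canonical divisor of $E$ is
$\pi^*K_{E_1}+(d-2)\Gamma$. So $\HH^0(E,\omega_E(-\Delta))$ consists of the
elements of $L$ that vanish at all the $P_i$. This space is one-dimensional,
and $\lambda$ is non-zero on it. This proves the second half of~(c).

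Finally, $\pi_*\calO(\Delta)=\calO(\Delta_1)$, and the only other direct image
is $\RR^{d-2}\pi_*\calO(\Delta)$, of length one at each $P_i$. Hence
$\HH^i(E,\calO(\Delta))=0$ for $i<d-2$, and the sequence
\[
0\to\HH^{d-2}(E,\calO(\Delta))\to\Bbbk^{r-1}\to
\HH^{d-1}(E_1,\calO(\Delta_1))\to\HH^{d-1}(E,\calO(\Delta))\to0
\]
is exact. Counting dimensions, we see that its first term is zero.
\end{proof}

Fix $E$, $\Delta$ and $V$. The divisor $m\Delta$ is Cartier. We view $\frakq$
as an ideal sheaf on $E$ cosupported at $y$. Let $\varpi:E'\to E$ be the
normalization of $E$ in $K'$; it is finite and purely inseparable.

\begin{discussion}\label{discussion:u}
Cover $E\minus\{y\}$ by finitely many affine open sets $U_\alpha$. Each
$U_\alpha\cap V$ is an affine open subset of $V_0\minus\{y\}$. On its preimage
in $\Spec\bar S$, the map $\partial^{p-1}$ is onto $\ker\partial$, by
Observation~\ref{observation:free}. So there is a regular function $u'_\alpha$
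there with $\partial u'_\alpha=1$. Passing to a
$\boldsymbol\mu_m$-eigencomponent, we may assume that
$u_\alpha=u'_\alpha/\chi$ belongs to $K'$. Then $\delta_0u_\alpha=1$, and
$\sigma_0u_\alpha=u'_\alpha\rho^{-h}$ is a section of $\varpi^*(h\Delta)$ over
$U_\alpha\cap V$. Fix an effective divisor $G$ supported in $E\minus V$ such
that, for every $\alpha$,
\[
\sigma_0u_\alpha\in\HH^0\bigl(\varpi^{-1}U_\alpha,
\calO_{E'}(\varpi^*(h\Delta+G))\bigr).
\]
\end{discussion}

\begin{lemma}\label{lemma:D}
There exist a smooth prime divisor $B\subseteq E$ missing $y$, a function
$\varphi\in\HH^0(E,\calO_E(B-G))$ with $\varphi(y)\neq0$, and an integer
$N\geq2$ prime to $p$, with the following properties. The $\rats$-divisor
\[
D=\Delta+\beta B,\qquad\beta=1-1/N,
\]
is ample, and $\HH^j(E,\frakq\calN)=0$ for $j>0$ whenever $\calN$ is one of
the sheaves
\begin{gather*}
\calO_E(\lfloor nD\rfloor)\ \ (n\geq2),\qquad
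\omega_E(\lceil nD\rceil)\ \ (n\geq1),\qquad
F_*\omega_E(\lceil nD\rceil)\ \ (n\geq1),\\
\calN_n=\ker\bigl(\Tr:F_*\omega_E(\lceil pnD\rceil)\to
\omega_E(\lceil nD\rceil)\bigr)\ \ (n\geq1).
\end{gather*}
\end{lemma}

\begin{proof}
We use Fujita's theorem~\cite{Fujita}: for a coherent sheaf $\calG$ and an
ample divisor $H$ on a projective variety, there exists $l_0$ such that
$\calG(lH+P)$ has no higher cohomology for all $l\geq l_0$ and all nef Cartier
divisors $P$. Choose a very ample $H$ with $H+3m\Delta$ nef. We will take a
general $B\in|rH|$ with $r\geq2$, so that $D$ is ample.

We have $\frakq F_*\calN=F_*(\frakq^{[p]}\calN)$, and
$\frakq\calN/\frakq^{[p]}\calN$ has finite length. So it is enough to treat
\[
\frakq^{[p]}\calO_E(\lfloor nD\rfloor),\qquad
\frakq^{[p]}\omega_E(\lceil nD\rceil),\qquad\frakq\calN_n .
\]
Write $n=qm+n'$ with $0\leq n'<m$. Put $l=\lfloor n\beta\rfloor$ in the first
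case and $l=\lceil n\beta\rceil$ in the others. Then $l\geq1$ and
$q\leq n\leq3l$. The three sheaves have the form $\calG(qm\Delta+lB)$, where
$\calG$ is, respectively,
\[
\frakq^{[p]}\calO_E(n'\Delta),\qquad\frakq^{[p]}\omega_E(n'\Delta),\qquad
\frakq\cdot\ker\bigl(F_*\omega_E(pn'\Delta-iB)\to\omega_E(n'\Delta)\bigr),
\]
with $i=pl-\lceil pn\beta\rceil\in\{0,\ldots,p-1\}$. The divisor $qm\Delta+lB$
is linearly equivalent to the sum of $l(r-1)H$ and the nef divisor
$qm\Delta+lH$.

Apart from those with $i>0$, the sheaves $\calG$ form a finite list that does
not depend on $B$ or $N$. Choose $r$ so large that Fujita's theorem applies to
them for all $l\geq1$ and that $rH-G$ is base-point-free. Now fix $B$ and
$\varphi$. The sheaves with $i>0$ form another finite list, for which the
vanishing holds when $l\geq l_1$, say. Choose $N\geq2pl_1$ prime to $p$. If
$pn<N$, then $i=0$. If $pn\geq N$, then $l\geq n/2\geq l_1$.
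\end{proof}

\begin{discussion}\label{discussion:Y}
Let $\sigma=\varphi\sigma_0$. Extend $\delta_0$ to a derivation $\delta$ of
$K'(t)$ by $\delta t=-\sigma t^p$. Define
\begin{gather*}
\calT=\bigoplus_{n\geq0}\varpi_*\calO_{E'}(\lfloor n\varpi^*D\rfloor)\,t^n,
\qquad T=\HH^0(E,\calT),\\
Y=\Spec_E(\calT\cap\ker\delta),\qquad X=\Spec(T\cap\ker\delta).
\end{gather*}
Since $\varpi^*D$ is ample, $T$ is a finitely generated normal graded domain.
The morphism $\Spec_E\calT\to\Spec T$ is projective, contracts the zero
section to the vertex, and is an isomorphism elsewhere. Moreover,
$\HH^d_{T_+}(T)_0=\HH^{d-1}(E',\calO_{E'})$. See~\cite{Demazure,Watanabe}.

The field $\ker\delta$ contains $K$ and all $p$th powers. Therefore $Y$ and
$X$ are $d$-dimensional normal varieties, homeomorphic to $\Spec_E\calT$ and
$\Spec T$. Let $o\in X$ be the image of the vertex. The natural morphism
$f:Y\to X$ is projective, and it is an isomorphism over $X\minus\{o\}$, since
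intersecting with $\ker\delta$ commutes with inverting $p$th powers. Taking
the constant term in $t$ identifies the reduced fibre over $o$ with $E$. We
use the filtrations of Discussion~\ref{discussion:filtrations} for
$E\subseteq Y$.
\end{discussion}

\begin{lemma}\label{lemma:local}
\begin{asparaenum}
\item Over an \'etale neighbourhood of $y$ in $V$, the pairs $(Y,E)$ and
$(\Spec A,V_0)$ are isomorphic.
\item Near $E\minus\{y\}$, the variety $Y$ has toric singularities and
$Y\minus E$ is smooth.
\item On $E\minus\{y\}$, we have $\gr_n\calO=\calO_E(\lfloor nD\rfloor)$ and
$\gr_n\omega=\omega_E(\lceil nD\rceil)$. Further,
$\gr_n\calK=F_*\omega_E(\lceil nD\rceil)$ if $p\nmid n$, and
$\gr_{pn}\calK=\calN_n$.
\item On all of $E$, we have $\gr_1\calO=\calO_E(\Delta)$, and $\bar\zeta$
lifts to $\HH^{d-1}_y(\calI_1)$.
\end{asparaenum}
\end{lemma}

\begin{proof}
(a): Near $y$, the algebra $\calT$ is that of $S^{(\mu)}$, by
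Notation~\ref{notation:t}. On an \'etale neighbourhood, choose a unit $\psi$
with $\psi^{p-1}=\varphi$. Then $\delta(\psi t)=-\sigma_0(\psi t)^p$. So the
substitution $t\mapsto\psi t$ carries the kernel of $\chi\partial$ onto the
kernel of $\delta$.

(b): Put $t_\alpha=t(1+\sigma u_\alpha t^h)$. Then
$\delta t_\alpha=-\sigma t^p+\sigma t^p=0$. By Discussion~\ref{discussion:u}
and the choice of $\varphi$, the function $\sigma u_\alpha$ is a section of
$\varpi^*(h\Delta+B)$ over $U_\alpha$. Since $h\Delta+B\leq hD$, we have
$\sigma u_\alpha t^h\in\calT(U_\alpha)$. Hence, over $U_\alpha$,
\[
\calS_\alpha:=\bigoplus_{n\geq0}\calO_E(\lfloor nD\rfloor)\,t_\alpha^n
\ \subseteq\ \calT\cap\ker\delta .
\]
Conversely, if $wt^n$ is the lowest term of a section of
$\calT\cap\ker\delta$, then $\delta_0w=0$, so $w$ is a section of
$\calO_E(\lfloor nD\rfloor)$. Thus the inclusion induces an isomorphism of
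associated graded algebras for the order in $t$. This order is the valuation
of $E$.

Let $c=pmN$. If $w$ is a local generator of $\calO_E(cD)$, then $wt^c$ is a
function on $Y$ with divisor $cE$, and the same holds for $wt_\alpha^c$ on
$\Spec\calS_\alpha$. So the two filtrations define the adic topologies along
$E$. It follows that $Y|_{U_\alpha}\to\Spec\calS_\alpha$ induces an
isomorphism of completions along $E$, and is \'etale there.

Away from $B$, the scheme $\Spec\calS_\alpha$ is a line bundle over
$U_\alpha$. Near a point of $B$, with local equation $z$, the algebra
$\calS_\alpha$ has the form $\calO_E[z\tau,z\tau^2,\ldots,z\tau^N]$. This has
toric singularities, all of them on the zero section.

(c): The first equality has just been proved. The canonical sheaf of
$\Spec\calS_\alpha$ is
\[
\bigoplus_{n\geq1}\omega_E(\lceil nD\rceil)\wedge t_\alpha^n\,d\log t_\alpha ,
\]
as one sees from the interior monomials $z^i\tau^n$, $0<n<Ni$, of the toric
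chart. The trace sends $\eta\wedge t_\alpha^n\,d\log t_\alpha$ to zero if
$p\nmid n$, and to $\Tr(\eta)\wedge t_\alpha^{n/p}\,d\log t_\alpha$ otherwise.
This gives the remaining equalities over $U_\alpha$. They do not depend on
$\alpha$, because the ratio of any two of the $t_\alpha$ is $1$ along $E$.

(d): Taking the coefficient of $t$ embeds $\gr_1\calO$ in $\calO_E(\Delta)$.
The embedding is onto away from $y$ by~(c). It is onto at $y$ by (a) and
Notation~\ref{notation:t}. The isomorphism in (a) carries $\zeta$ to a lift of
$\psi\bar\zeta=\psi(y)\bar\zeta$, and $\psi(y)\in\Bbbk^\times$.
\end{proof}

By (a) and (b), $Y\minus E$ is smooth near $E$. Replace $X$ by an affine
neighbourhood of $o$, and $Y$ by its preimage, so that $X\minus\{o\}$ is
smooth. Then $Y\minus\{y\}$ has toric singularities.

\begin{proposition}\label{proposition:cohomology}
\begin{asparaenum}
\item $\HH^j(Y,\calF)=0$ for $j>0$ and $\calF=\calI_2$, $\omega_Y$, $\calK$.
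\item $\HH^j(Y,\calO_Y)=0$ for $j\neq0,d-1$.
\item $\HH^{d-1}_y(\calO_Y)\to\HH^{d-1}(Y,\calO_Y)$ is an isomorphism of
one-dimensional vector spaces.
\end{asparaenum}
\end{proposition}

\begin{proof}
(a): Let $\calG$ be a graded piece of the filtration $(\calF_n)$ of $\calF$.
It is torsion-free, and by Lemma~\ref{lemma:local}(c) it agrees away from $y$
with one of the reflexive sheaves $\calN$ of Lemma~\ref{lemma:D}. So
$\calG\subseteq\calN$, with quotient $\HH^1_y(\calG)$. By
Lemma~\ref{lemma:local}(a) and Discussion~\ref{discussion:filtrations},
$\frakq$ kills this quotient. Hence $\frakq\calN\subseteq\calG$, with quotient
of finite length, and so $\calG$ has no higher cohomology. The same is then
true of every $\calF/\calF_n$.

Since $cE$ is Cartier for $c=pmN$, we have
$\calF_{n+pc}\subseteq\calI_c\calF_n$. Also
$\calI_1\calF_n\subseteq\calF_{n+1}$. So the filtration defines the adic
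topology along $E$. For $j>0$, the module $\HH^j(Y,\calF)$ is supported at
$o$, and it vanishes by the theorem on formal functions.

(b) and (c): By (a), Lemma~\ref{lemma:base}(b) and Lemma~\ref{lemma:local}(d),
the maps
\[
\HH^j(Y,\calO_Y)\longleftarrow\HH^j(Y,\calI_1)\longrightarrow
\HH^j(E,\calO_E(\Delta))
\]
are isomorphisms for $j>0$. Lemma~\ref{lemma:base}(c) now gives~(b). It also
shows that a lift of $\bar\zeta$ to $\HH^{d-1}_y(\calI_1)$ maps to a basis of
$\HH^{d-1}(Y,\calO_Y)$. This map factors through $\HH^{d-1}_y(\calO_Y)$, which
is one-dimensional by Proposition~\ref{proposition:germ}(a).
\end{proof}

\section{Theorem~\ref{theorem:genus}}

We keep the morphism $f:Y\to X$ of the previous section. Write $(R,\frakm)$
for $\calO_{X,o}$, and $U=Y\minus E=X\minus\{o\}$.

\begin{lemma}\label{lemma:CM}
$R$ is Cohen--Macaulay, and Frobenius is injective on $\HH^d_\frakm(R)$.
\end{lemma}

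\begin{proof}
The ring $R$ is normal, and $\HH^{i+1}_\frakm(R)=\HH^i(U,\calO_U)$ for
$i\geq1$. Consider the exact sequence
\[
\HH^i(Y,\calO_Y)\to\HH^i(U,\calO_U)\to\HH^{i+1}_E(Y,\calO_Y)\to
\HH^{i+1}(Y,\calO_Y).
\]
Discussion~\ref{discussion:duality} applies, by
Propositions~\ref{proposition:germ}(a) and~\ref{proposition:cohomology}(a).
Hence $\HH^i_E(Y,\calO_Y)=0$ for $i\leq d-2$, and
$\HH^{d-1}_E(Y,\calO_Y)=\HH^{d-1}_y(\calO_Y)$. Parts (b) and (c) of
Proposition~\ref{proposition:cohomology} now give $\HH^i(U,\calO_U)=0$ for
$1\leq i\leq d-2$, so $R$ is Cohen--Macaulay. They also give an isomorphism
\[
\HH^d_\frakm(R)\simeq\HH^d_E(Y,\calO_Y),
\]
which is compatible with Frobenius.

The map $\Tr:F_*\omega_Y\to\omega_Y$ is surjective away from $y$, where the
singularities are toric. It is surjective at $y$ by
Proposition~\ref{proposition:germ}(a). Since $\HH^1(Y,\calK)=0$, it is
surjective on global sections. By duality, Frobenius is injective on
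$\HH^d_E(Y,\calO_Y)$.
\end{proof}

\begin{lemma}\label{lemma:Frational}
$R$ is $F$-rational.
\end{lemma}

\begin{proof}
Since $T^p\subseteq T\cap\ker\delta\subseteq T$, Frobenius on
$\HH^d_\frakm(R)$ factors through the natural map
$\iota:\HH^d_\frakm(R)\to\HH^d_{T_+}(T)$. So $\iota$ is injective, by
Lemma~\ref{lemma:CM}.

Let $\eta\in0^*_{\HH^d_\frakm(R)}$. By Remark~\ref{remark:Frational}, the
elements $F^e(\iota\eta)$ lie in a finite-dimensional vector space, so their
homogeneous components have bounded degrees. Frobenius multiplies degrees by
$p$. Hence, for $e\gg0$, the element $F^e(\iota\eta)$ lies in
$\HH^d_{T_+}(T)_0=\HH^{d-1}(E',\calO_{E'})$. Frobenius on this group factors
through $\HH^{d-1}(E,\calO_E)=0$, because $(K')^p\subseteq K$. Therefore
$F^{e+1}(\eta)=0$, and $\eta=0$ by Lemma~\ref{lemma:CM}. Now use
Remark~\ref{remark:Frational}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:genus}]
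Part (a) has been proved. For (b), use Lemma~\ref{lemma:local}(a) to transport
the ideal $A_{\geq l}$ of Observation~\ref{observation:graded} to an ideal on
$Y$ cosupported at $y$. Let $Y^\sharp\to Y$ be its blow-up. Then $Y^\sharp$
has toric singularities. The higher direct images of $\calO_{Y^\sharp}$ on $Y$
vanish, since the local cohomology of $A$ lies in negative degrees.

Let $Z\to Y^\sharp$ be a desingularization as in Remark~\ref{remark:toric}.
Then $Z\to X$ is a projective desingularization, and
$\HH^i(Z,\calO_Z)=\HH^i(Y,\calO_Y)$ for every $i$. These groups are given by
Proposition~\ref{proposition:cohomology}. By~\cite[Theorem~1]{CR}, they are
the same for every desingularization $\pi:Z\to X$.

Dualizing the triangle $\calO_X\to\mathbf R\pi_*\calO_Z\to\Bbbk[1-d]$ on the
Cohen--Macaulay variety $X$ gives an exact sequence
\[
0\to\pi_*\omega_Z\to\omega_X\to\Bbbk\to\RR^1\pi_*\omega_Z\to0 .
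\]
The map $\pi_*\omega_Z\to\omega_X$ is onto, because $R$ is
pseudo-rational~\cite[Theorem~3.1]{Smith}. Hence
$\HH^1(Z,\omega_Z)\simeq\Bbbk$.
\end{proof}

\section{Theorem~\ref{theorem:rees}}

\begin{proof}[Proof of Theorem~\ref{theorem:rees}]
Each of the morphisms $Z\to Y^\sharp\to Y\to X$ has an effective Cartier
divisor, lying over $o$, whose negative is relatively ample. For the first,
this holds because $Y^\sharp$ is $\rats$-factorial. The second is a blow-up
centred at $y$. For the third, take $pmNE$, whose negative restricts to the
ample divisor $pmND$ on $E$. A suitable positive combination of the pull-backs
of these divisors is an effective divisor $\Theta$ on $Z$, lying over $o$,
with $-\Theta$ ample over $X$.

Base-change to $\Spec R$, and put $I=\HH^0(Z,\calO_Z(-l\Theta))$ for a large
and sufficiently divisible $l$. Then $I$ is $\frakm$-primary, and
$I^n=\HH^0(Z,\calO_Z(-nl\Theta))$ for all $n$. So $\Rees_R(I)$ is normal, and
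$\Proj\Rees_R(I^n)=Z$ for every $n\geq1$. If some $\Rees_R(I^n)$ were
Cohen--Macaulay, then $\HH^i(Z,\calO_Z)$ would vanish for every
$i>0$~\cite[Theorem~(4.1)]{Lip94}. This contradicts
Theorem~\ref{theorem:genus}.
\end{proof}

\end{document}
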